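\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\D}{\mathbb{D}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\htop}{h_{\textnormal{top}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{step}{Step}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[MMEs for polynomial dynamics on the Berkovich line]{Measures of maximal entropy for polynomial dynamics on the Berkovich line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study polynomials over a non-archimedean field of characteristic zero acting on the Berkovich line, which over $\mathbb{C}_p$ is a dendrite. Unlike in complex dynamics, the canonical measure of such a map need not maximize entropy. The main theorem shows that a measure of maximal entropy nevertheless exists for every polynomial over $\overline{\mathbb{Q}}_p$, and for every polynomial with a repelling periodic point. In the latter case there are at most two ergodic ones. No assumption is made on wild ramification or on the critical orbits. We also compute the entropy in a family where the maximal measure has zero Lyapunov exponent. It follows that the entropy of a $p$-adic polynomial need not be the logarithm of an algebraic integer.
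\end{abstract}

\maketitle

\section{Introduction}

Topological entropy counts the orbits of a dynamical system. By the variational principle, it is also the least upper bound of the entropies of the invariant probability measures. An ergodic measure which reaches this bound is called a measure of maximal entropy (MME). Whether MMEs exist, and how many there are, is among the first things one wants to know about a class of systems.

Positive answers usually come from regularity. Newhouse showed that $C^\infty$ maps of compact manifolds have MMEs \cite{Newhouse}. Buzzi, Crovisier and Sarig showed that a $C^\infty$ surface diffeomorphism of positive entropy has finitely many \cite{BCS}. A complex rational map of degree $d\ge2$ has entropy $\log d$ and exactly one MME, the limit distribution of preimages \cite{FLM,Lyubich,Mane}.

In dimension one the usual tool is a countable Markov graph, which carries an MME exactly when it is positive recurrent \cite{Gurevich}. Such graphs give existence and finiteness for piecewise monotone interval maps of positive entropy \cite{Hofbauer}. They also give mixing $C^r$ interval maps with no MME \cite{Ruette}.

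Much less is known on dendrites. Oprocha and Tomaszewski \cite{OT} proved that every transitive map of the Gehman dendrite with invariant endpoint set is a limit of mixing Markovian maps with a unique MME, and also of such maps with none. Mixing and a Markov structure are therefore not enough. They ask how much of the classical theory survives on such spaces, and which properties of a map force an MME.

We take up this problem for the dendrite maps that come from algebra. A rational function over a non-archimedean field acts on the Berkovich projective line, which over $\mathbb{C}_p$ is the universal dendrite of Wa\.zewski \cite{HLP}. The action is piecewise affine along arcs, with integer slopes. Its ergodic theory was founded by Favre and Rivera-Letelier \cite{FRL10}. They showed that the entropy is carried by the Julia set and can be smaller than $\log d$. They also showed that the limit distribution of preimages, called the canonical measure, need not be an MME. Further examples were computed with countable Markov graphs in \cite{Bajpai}. More recently, Favre and Rivera-Letelier treated tame maps, whose entropy is the logarithm of an integer \cite{FRL25}. For wild maps, where local degrees may be divisible by the residue characteristic, we know of no general result on the following question.

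\begin{question}\label{que:main}
Does a polynomial over a non-archimedean field have a measure of maximal entropy?
\end{question}

We address Question~\ref{que:main} over fields of characteristic zero and arbitrary residue characteristic. Theorems~\ref{thm:main} and~\ref{thm:example} give the following.
\begin{enumerate}
\item Every polynomial with coefficients in $\overline{\mathbb{Q}}_p$ has an MME.
\item Every polynomial with a repelling periodic point has at least one and at most two MMEs. There can be two only if one of them has zero Lyapunov exponent.
\item There is an explicit family in which the MME is unique, has zero Lyapunov exponent, and differs from the canonical measure. In this family $\exp\htop$ need not be an algebraic integer. Over a field with value group $\mathbb{R}_{>0}$ it fills an interval.
\end{enumerate}
We do not know whether two MMEs actually occur.

The difficulty is that a wild polynomial can map a disc with degree $p$ while all sufficiently small subdiscs are mapped injectively. This is the phenomenon behind Benedetto's wandering domains \cite{Ben02}. The number of preimages of a disc then depends on its size, and entropy can hide at small scales. We record the size as an extra coordinate, called depth, and pass to a limit of almost maximal measures. If the limit stays at finite depth, we show that actual discs can follow it forever. This gives a Gibbs estimate and hence an MME. If the limit escapes to infinite depth, it leads to a variational problem with a constraint on the Lyapunov exponent. We show that the solution of that problem is ergodic.

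Several ideas are adapted from elsewhere. The concatenation arguments follow Bowen \cite{Bowen}, and free families of inverse branches are used as in \cite{IRRL}. The modified derivative in Lemma~\ref{lem:weight} is modelled on the treatment of exceptional complex maps by Makarov and Smirnov \cite{MS}. Lemma~\ref{lem:chi} is an analogue of \cite{Przytycki}. The relation between the sign of the exponent and wild ramification is studied in \cite{FRL25}.

Section~2 collects the background. Section~3 relates entropy to local degrees and develops the tools for finite and infinite depth. Section~4 proves the main theorem and computes the example. Section~5 describes what remains open.

\section{Preliminaries}

Throughout, $K$ is an algebraically closed field of characteristic zero, complete for a nontrivial non-archimedean absolute value. For $g\in K[z]$ we write $g_j=g^{(j)}/j!$. The facts in Sections~\ref{sec:disc} and~\ref{sec:poly} are standard; see \cite{BR,Ben19}.

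\subsection{The Berkovich disc}\label{sec:disc}

The Berkovich unit disc $\D$ is the compact space of multiplicative seminorms on $K[z]$ which extend the absolute value and satisfy $|z|\le1$. We write $|g|(x)$ for the value of $x\in\D$ at $g$. It is continuous in $x$. Every closed subdisc of $D=\{|z|\le1\}$ defines a point of $\D$ through its supremum norm, and we identify the two. Discs of radius zero are called \emph{classical} points.

We say that $x$ is \emph{below} $y$, and write $x\le y$, if $|g|(x)\le|g|(y)$ for all $g$. For discs this is inclusion. Any two points have a least upper bound $x\vee y$, and the points above $x$ form an arc ending at $D$. The \emph{depth} of $x$ is
\[
t(x)=-\log\inf_{c\in K}|z-c|(x)\in[0,\infty].
\]
It is infinite exactly at classical points. For $c\in D$ we have $-\log|z-c|(x)=t(x\vee c)$. If $g$ has no zero below $y$, then $|g|$ is constant below $y$. Cauchy's inequality reads $|g_j|(x)\le e^{jt(x)}|g|(x)$.

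\subsection{Notions from topological dynamics}

We refer to \cite{Walters} for entropy and the variational principle. All measures are probabilities, and MMEs are ergodic by definition. We use Gibbs' inequality: if $(p_j)$ is a probability vector and $\sum r_j\le1$, then $-\sum p_j\log p_j\le-\sum p_j\log r_j$, with equality only if $p_j=r_j$ for all $j$. We also use two classical facts, the second of which is due to Atkinson \cite{Atkinson}.

\begin{lemma}\label{lem:erg}
Let $T$ preserve a probability measure.
\begin{enumerate}
\item If $g$ is finite and measurable, and $g-g\circ T$ is bounded below by an integrable function, then $g-g\circ T$ is integrable with integral zero.
\item Let $T$ be ergodic, $g$ integrable with integral zero, and $E$ of positive measure. For almost every $\omega$, the Birkhoff sums $S_ng(\omega)$ are bounded along an infinite sequence of times $n$ with $T^n\omega\in E$.
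\end{enumerate}
\end{lemma}

\subsection{Polynomial maps}\label{sec:poly}

Fix $f\in K[z]$ of degree $d\ge2$. It acts continuously on the Berkovich line and preserves the order. A point is classical if and only if its image is. Let $\deg(x)$ and $\deg_n(x)$ be the local degrees of $f$ and $f^n$ at $x$. Local degrees are multiplicative and have the following properties.
\begin{enumerate}
\item[(P1)] If $x\le f(y)$, then the degrees of the preimages of $x$ below $y$ add up to $\deg(y)$. In particular, $\deg$ is nondecreasing. Along a decreasing sequence of points it is eventually equal to the degree of the infimum.
\item[(P2)] For $x\le y$, the map $f$ sends the arc $[x,y]$ homeomorphically onto $[f(x),f(y)]$. The derivative of $t\circ f$ with respect to $t$ is $\deg$, except at finitely many points.
\item[(P3)] Put
\[
\Phi(x,\tau)=\min_{1\le j\le d}\bigl(j\tau-\log|f_j|(x)\bigr),\qquad \Phi(x,\infty)=\infty.
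\]
Then $t(f(x))=\Phi(x,t(x))$. If $x$ is not classical, then $\deg(x)$ is the largest index attaining this minimum.
\end{enumerate}
For non-classical $x$, let $\iota(x)$ be the \emph{smallest} index attaining the minimum in $\Phi(x,t(x))$. Let $S$ be the finite set of zeros of $f_1f_2\cdots f_d$. It contains the critical points. A point is \emph{special} if it lies above a point of $S$. Below a point that is not special, the function $\Phi(x,\cdot)$ does not depend on $x$.

After a linear conjugacy we may assume that $f^{-1}(\D)\subset\D\setminus\{D\}$. The \emph{$n$-th level} is the finite set $\Lev_n=f^{-n}(D)$, and its elements are \emph{level points}. They are disjoint discs, and for $n\ge1$ each lies strictly below a unique element of $\Lev_{n-1}$. The \emph{Julia set} $J$ consists of the infima of decreasing sequences with one point in each level. For $x\in J$ we denote this sequence by $x^{(n)}$, so that $f(x^{(n)})=(f(x))^{(n-1)}$. The arcs joining $J$ to $D$ form a dendrite, and the points of $J$ are endpoints of it.

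We also view $\Lev_n$ as a partition of $J$ into clopen sets. These partitions generate the topology, and $f^n$ maps each element of $\Lev_n$ onto $J$. An ergodic measure on $J$ is either \emph{classical} or \emph{non-classical}, according to the type of almost every point. A \emph{repelling periodic point} is a point $z\in K$ with $f^n(z)=z$ and $|(f^n)'(z)|>1$. Such a point lies in $J$.

Put $a_n=\#\Lev_n$. By (P1), every point of $\D$ has at least $a_n$ preimages under $f^n$. Hence $a_{n+m}\ge a_na_m$, and
\begin{equation}\label{eq:h}
h:=\lim_{n\to\infty}\tfrac1n\log a_n\le\log d,\qquad a_n\le e^{nh}.
\end{equation}
If $h=0$, then $J$ is one point and the main theorem is trivial. \emph{From now on we assume $h>0$.}

\section{Polynomial dynamics and measures of maximal entropy}

\subsection{Entropy and local degrees}

For a measure $\nu$ on $J$ and $n\ge1$, put
\[
F_n(\nu)=H_\nu(\Lev_n\mid f^{-1}\Lev_{n-1})+\int\log\deg(x^{(n)})\,d\nu.
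\]
This function of $\nu$ is continuous and concave. For an invariant measure $\mu$, let $q(x)$ be the conditional probability of $x$ in the finite fibre $f^{-1}(f(x))$, and put
\[
F(\mu)=h_\mu+\int\log\deg\,d\mu.
\]

\begin{lemma}\label{lem:entropy}
The sequence $F_n(\nu)$ is nonincreasing for every $\nu$. If $\mu$ is invariant, then $h_\mu=-\int\log q\,d\mu$ and $F_n(\mu)\to F(\mu)$. Moreover, $-\frac1n\log\mu(x^{(n)})$ converges in $L^1$ to the conditional expectation of $-\log q$ with respect to the invariant sets. Consequently, $F$ is upper semicontinuous and $\htop(J,f)=h$.
\end{lemma}

\begin{proof}
For $N\ge n$, split the conditional information as
\[
I_N:=I(\Lev_N\mid f^{-1}\Lev_{N-1})=I(\Lev_n\mid f^{-1}\Lev_{N-1})+I(\Lev_N\mid\Lev_n\vee f^{-1}\Lev_{N-1}).
\]
Given $x^{(n)}$ and $f(x^{(N)})$, the degrees of the possible points $x^{(N)}$ add up to $\deg(x^{(n)})$. By Gibbs' inequality, the last term has integral at most
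\[
\int\log\frac{\deg(x^{(n)})}{\deg(x^{(N)})}\,d\nu.
\]
This proves $F_N\le F_n$.

Let $\nu=\mu$ be invariant, and let $\mathcal B$ be the Borel $\sigma$-algebra. The last integral tends to zero as $n\to\infty$, uniformly in $N$. As $N\to\infty$, the first term of the splitting tends in $L^1$ to $I(\Lev_n\mid f^{-1}\mathcal B)$, which increases to $-\log q$. Thus $I_N\to-\log q$ in $L^1$. Since $-\log\mu(x^{(N)})=\sum_{j<N}I_{N-j}(f^jx)$, the ergodic theorem gives the stated convergence in $L^1$.

The partition $\Lev_{N+n}$ refines $\bigvee_{j\le N}f^{-j}\Lev_n$. Therefore
\[
H_\mu(\Lev_n\mid f^{-1}\mathcal B)\le h_\mu(f,\Lev_n)\le\lim_{N\to\infty}\tfrac1NH_\mu(\Lev_N)=-\int\log q\,d\mu.
\]
Letting $n\to\infty$ gives the formula for $h_\mu$. It follows that $F_n(\mu)\to F(\mu)$ and that $h_\mu\le h$. Conversely, $f^n$ factors onto the full shift on $a_n$ symbols, so $\htop(J,f)\ge h$.
\end{proof}

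The next condition plays the role of positive recurrence.

\begin{lemma}\label{lem:gibbs}
If $a_n\ge ce^{nh}$ for some $c>0$ and all $n$, then $f$ has an MME.
\end{lemma}

\begin{proof}
Let $\nu_n$ give equal mass to the elements of $\Lev_n$, and let $\mu$ be a limit point of $\frac1n\sum_{j<n}f^j_*\nu_n$. For $B\in\Lev_N$ and $j\le n-N$, at least $a_ja_{n-j-N}$ points $V\in\Lev_n$ satisfy $f^j(V)\le B$. Together with \eqref{eq:h} this gives $\mu(B)\ge c^2e^{-Nh}$.

Fix $\varepsilon>0$. At most $e^{N(h-\varepsilon)}$ elements of $\Lev_N$ have measure greater than $e^{-N(h-\varepsilon)}$. For large $N$, the others have total measure at least $c^3/2$. Hence the $L^1$ limit in Lemma~\ref{lem:entropy} is at least $h$ on an invariant set of measure at least $c^3/2$. The normalized restriction of $\mu$ to this set has entropy $h$, and almost all its ergodic components are MMEs.
\end{proof}

\subsection{Lyapunov exponents and backward orbits}

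For $t(x)\le\tau<\infty$, put
\begin{equation}\label{eq:delta}
\Delta(x,\tau)=\tau-\log|f'|(x)-\Phi(x,\tau)=\max_j\Bigl(\log\frac{|f_j|(x)}{|f'|(x)}-(j-1)\tau\Bigr).
\end{equation}
Let $\Delta(x,\infty)=0$ and $\Delta(x)=\Delta(x,t(x))$. Since $jf_j=(f')_{j-1}$, Cauchy's inequality gives
\[
0\le\Delta\le T_0:=\max_{1\le j\le d}\log|j|^{-1}.
\]
The function $\Delta(x,\tau)$ is continuous wherever $x$ is not a critical point. The \emph{Lyapunov exponent} of an invariant measure is $\chi(\mu)=\int\log|f'|\,d\mu$.

\begin{lemma}\label{lem:chi}
The function $\log|f'|$ is integrable for every invariant measure. If $\mu$ is ergodic and classical, then $\chi(\mu)\ge0$ and $F(\mu)=h_\mu$. If $\mu$ is ergodic and non-classical, then $\chi(\mu)\le0$, with equality if and only if $\iota=1$ almost everywhere.
\end{lemma}

\begin{proof}
By \eqref{eq:delta} and invariance,
\[
\int\bigl(\log|f'|(x^{(n)})+\Delta(x^{(n)})\bigr)\,d\mu=\int\bigl(t(x^{(n)})-t(x^{(n-1)})\bigr)\,d\mu\ge0.
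\]
Monotone convergence gives $\chi(\mu)\ge-T_0$. In particular, the critical points have measure zero. At any other classical point, $\deg(x)=1$ and $\Delta(x^{(n)})\to0$. This settles the classical case.

In the non-classical case $\log|f'|+\Delta=t-t\circ f$, so $\chi(\mu)=-\int\Delta\,d\mu$ by Lemma~\ref{lem:erg}. Finally, $\Delta(x)=0$ means that $\iota(x)=1$.
\end{proof}

It can happen that all long backward orbits leaving a repelling cycle pass through critical points. To allow for this, we change $|f'|$ by a singular coboundary.

\begin{lemma}\label{lem:weight}
There is a function $w=C\prod_c|z-c|^{b(c)}$, with $C>0$, $b(c)\ge0$ and $c$ ranging over the critical points, which has the following properties.
\begin{enumerate}
\item For ergodic $\mu$, the finite number $\lambda(\mu)=\int\log w\,d\mu$ equals $\chi(\mu)$, unless $\mu$ is carried by a repelling cycle. In that case both are positive.
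\item For each repelling cycle there are infinitely many points of $K$ whose forward orbits land on the cycle and contain no zero of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be a repelling cycle. Its backward orbit is infinite, since a finite completely invariant set consists of critical points. For $y$ in this backward orbit let $e(y)=\deg_n(y)$, where $f^n(y)\in O$. These numbers are bounded, because the orbit of $y$ passes through each critical point at most once. Let $k_O$ be the least integer such that $e(y)\le k_O$ for infinitely many $y$. Put $r(y)=\min(1,e(y)/k_O)$. For points that land on no repelling cycle, put $r(y)=1$.

We have $k_O=1$ unless a critical point lands on $O$. Hence $r=1$ outside a finite set. Let $\varphi=\prod_y|z-y|^{1-r(y)}$. Then
\[
w:=|f'|\,\frac{\varphi}{\varphi\circ f}=C\prod_c|z-c|^{b(c)},\qquad b(c)=\deg(c)\,r(f(c))-r(c).
\]
If $c$ lands on $O$, then $b(c)=\min(\deg(c),e(c)/k_O)-\min(1,e(c)/k_O)$. This is nonnegative, and it is positive only if $c$ is critical and $e(c)>k_O$. For all other points $b(c)=\deg(c)-1$. Thus $w$ has the stated form, and the points with $e(y)\le k_O$ satisfy (2).

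By Lemma~\ref{lem:chi}, $\log w$ is integrable. If $\mu$ is not carried by a repelling cycle, then $\log\varphi$ is finite almost everywhere, and Lemma~\ref{lem:erg} gives $\lambda(\mu)=\chi(\mu)$. On $O$, evaluating the product of $w$ along the cycle at nearby points gives $\lambda=\chi/k_O>0$.
\end{proof}

To an ergodic measure $\mu$ we associate its \emph{random backward orbit} $(x_k)_{k\ge0}$. Here $x_0$ has law $\mu$, and $x_k$ is chosen in $f^{-1}(x_{k-1})$ with probability $q(x_k)$. This process is stationary and ergodic. Note that $f(x_k^{(m+k)})=x_{k-1}^{(m+k-1)}$.

\begin{lemma}\label{lem:avoid}
Let $\mu$ be ergodic.
\begin{enumerate}
\item Suppose that $h_\mu>0$, or that $\mu$ is non-atomic and non-classical and $f$ is defined over a finite extension of $\mathbb{Q}_p$. Then almost surely $x_k^{(k)}$ is special for only finitely many $k$, and there is $m$ such that no $x_k^{(m+k)}$ is special.
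\item Suppose that $\chi(\mu)>0$. Then almost surely there is $m$ such that $\deg(x_k^{(m+k)})=1$ for all $k\ge1$. Moreover, $f$ has a repelling periodic point.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $h_\mu(f,\Lev_n)>\varepsilon>0$. By the Shannon--McMillan--Breiman theorem, almost surely the word $(x_j^{(n)})_{n\le j\le k}$ has probability at most $e^{-\varepsilon k}$ for all large $k$. For $c\in S$, the condition $c\le x_k^{(k)}$ determines this word. The first assertion follows from the Borel--Cantelli lemma.

In the second case, let $K_0$ be a finite extension of $\mathbb{Q}_p$ containing $S$ and the coefficients of $f$. The events ``the disc $x_k^{(k)}$ meets $K_0$'' decrease with $k$. Since $K_0\cap D$ is compact, their probabilities tend to the measure of the set of points of $J$ lying above a point of $K_0$. Distinct points of $J$ are incomparable, so by compactness only finitely many points of this set have depth below any given bound. The set therefore has measure zero, and the first assertion follows again.

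In both cases $\mu$ is non-atomic, so almost surely no $x_k$ is special. The finitely many remaining times $k$ are then dealt with by taking $m$ large.

(2) The measure is classical. Let $e^{-\kappa(x)}$ be the distance from $x$ to the critical set. Since $\kappa$ is integrable, $\kappa(x_k)=o(k)$ almost surely. So for large $T$,
\[
t_k:=T+\sum_{j=1}^k\log|f'(x_j)|>|\kappa(x_k)|+T_0\qquad\text{for all }k\ge0.
\]
Let $y_k$ be the disc of depth $t_k$ around $x_k$. The function $|f'|$ is constant on the open disc of radius $e^{-\kappa(x_k)}$ around $x_k$. Hence $|f_j|(y_k)\le e^{T_0+(j-1)\kappa(x_k)}|f'(x_k)|$. By (P3), $\deg(y_k)=1$ and $f(y_k)=y_{k-1}$. It suffices to take $m$ with $x_0^{(m)}\le y_0$.

By recurrence, some $x_k^{(m+k)}$ lies strictly below $x_0^{(m)}$. The corresponding inverse branch of $f^k$ is a contraction, and its fixed point is repelling.
\end{proof}

Our distortion estimates come from one identity. For $B\in\Lev_k$, $y'\le B$ and $c\in K$, put
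\[
\ell_c(y')=\log|z-c|(B)-\log|z-c|(y')\ge0.
\]
This vanishes unless $c\le B$.

\begin{lemma}\label{lem:sum}
If $c\le B\in\Lev_k$ and $y\in\D$ is not classical, then
\[
\sum_{y'\le B,\ f^k(y')=y}\deg_k(y')\,\ell_c(y')=t(y\vee f^k(c))\le t(y).
\]
\end{lemma}

\begin{proof}
The number $\ell_c(y')$ is the length, measured by $t$, of the set of points $v\in[c,B]$ above $y'$. For fixed $v$, the degrees of the points $y'\le v$ add up to $\deg_k(v)$ if $y\le f^k(v)$, and to zero otherwise. Integrate over $v$ and use (P2).
\end{proof}

\subsection{Dominated measures}

For a non-classical ergodic measure put
\[
G(\mu)=F(\mu)-\int\log\iota\,d\mu=h_\mu+\int\log\frac{\deg}{\iota}\,d\mu.
\]
The extra term counts the branching of discs which follow $\mu$ at a slightly greater depth. We need to know when level points can do this forever.

\begin{definition}
Let $m\ge0$, and let $U$ be a level point. On the event $U\le x_0^{(m)}$, put $B_k=x_k^{(m+k)}$ and $y_0=U$. Given the backward orbit and $y_0,\dots,y_{k-1}$, choose $y_k$ among the preimages of $y_{k-1}$ below $B_k$, with probability $\deg(y_k)/\deg(B_k)$. We call $\mu$ \emph{dominated} if, for some $m$ and $U$, with positive probability $U\le x_0^{(m)}$ and
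\begin{equation}\label{eq:dom}
\deg(y_k)\le\iota(x_k)\qquad\text{for all }k\ge1.
\end{equation}
\end{definition}

If $g$ is locally constant on $J$, then its $n$-step Birkhoff average varies by $O(1/n)$ on each element of $\Lev_n$. We call it the average of $g$ along that element.

\begin{lemma}\label{lem:spread}
Let $\mu$ be dominated, with $G(\mu)\ge h$. Then $G(\mu)=h$, and there is $c>0$ with the following property. For every locally constant $g$, every $\varepsilon>0$ and all large $n$, the average of $g$ is within $\varepsilon$ of $\int g\,d\mu$ along at least $ce^{nh}$ elements of $\Lev_n$. In particular, $f$ has an MME.
\end{lemma}

\begin{proof}
For a level point $y$ and $s>h$, consider
\[
\sum_ne^{-sn}\,\#f^{-n}(y)\Big/\sum_ne^{-sn}a_n.
\]
For $y\in\Lev_j$ this ratio lies between $1$ and $e^{sj}$. A diagonal limit as $s\downarrow h$ gives a finite function $u\ge1$ with $\sum_{f(y')=y}u(y')\le e^hu(y)$. Put
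\[
R_n=\prod_{k=1}^n\frac{\deg(x_k)}{q(x_k)\deg(y_k)}.
\]
Given $x_0$, the probability of the pair $(x_n,y_n)$ multiplied by $R_n$ equals $\deg_n(x_n)/\deg_n(B_n)$. For fixed $y_n$, these numbers add up to at most one by (P1). Hence
\begin{equation}\label{eq:count}
\E\bigl(R_n\,;\,y_n\in Y\bigr)\le\#Y\qquad\text{for every set }Y.
\end{equation}
The same computation for one step shows that $e^{-nh}u(y_n)R_n$ is a nonnegative supermartingale. It is therefore almost surely bounded.

Let $S_n=\sum_{k=1}^n\psi(x_k)$, where $\psi=-\log q+\log(\deg/\iota)-h$. Then $\int\psi\,d\mu=G(\mu)-h\ge0$. On the event \eqref{eq:dom} we have $e^{S_n}\le e^{-nh}R_n$. So $\Gamma=\sup_{n\ge0}S_n$ is finite with positive probability, and hence almost surely by ergodicity.

If $\sigma$ is the shift on backward orbits, then $S_1\le\Gamma-\Gamma\circ\sigma$. By Lemma~\ref{lem:erg}, $G(\mu)=h$ and equality holds almost surely. Thus $S_n\ge-\Gamma\circ\sigma^n$ for all $n$.

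Let $3\alpha$ be the probability of the event \eqref{eq:dom}, and choose $A$ with $\Prob(\Gamma>A)<\alpha$. For large $n$, with probability at least $\alpha$ we have \eqref{eq:dom}, $S_n\ge-A$, and $|\frac1n\sum_{k=1}^ng(x_k)-\int g\,d\mu|<\varepsilon/2$. By \eqref{eq:count}, $y_n$ takes at least $\alpha e^{-A}e^{nh}$ values on this event. These are level points whose level exceeds $n$ by a constant. Since $x_k$ and $y_k$ lie below the same $B_k$, they have the required averages. Lemma~\ref{lem:gibbs} gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:dom}
If $f$ has a repelling periodic point, then every non-classical ergodic measure with $G(\mu)>0$ is dominated.
\end{theorem}

\begin{proof}
The forward orbits of the points of $S$ meet the backward orbit of a repelling cycle in a finite set. So there is a classical $z_0\in J$ on none of these forward orbits. We take $m=0$ and $U=z_0^{(N)}$, where $N$ will be large. Then $T=t(U)$ tends to infinity with $N$.

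Put $\Pi_k=\iota(x_1)\cdots\iota(x_k)$ and $\eta_k=\sum_{c\in S}(\ell_c(x_k)+\ell_c(y_k))$. Here the zeros are counted with multiplicity, and $\ell_c$ refers to $B_k\in\Lev_k$. Then
\begin{equation}\label{eq:eta}
\bigl|\log|f_j|(x_k)-\log|f_j|(y_k)\bigr|\le\eta_k\qquad\text{for all }j.
\end{equation}
Given the backward orbit, $y_k$ has probability $\deg_k(y_k)/\deg_k(B_k)$, and $\deg_k(B_k)\ge\deg_k(x_k)$. Applying Lemma~\ref{lem:sum} to $x_0$ and to $U$, we obtain
\[
\E\Bigl(\sum_{k\ge1}\Pi_k\eta_k\Bigm|(x_k)\Bigr)\le\sum_{k\ge1}\frac{\Pi_k}{\deg_k(x_k)}\sum_{c\in S,\ c\le B_k}\Bigl(t(x_0)+\min\bigl(T,-\log|z_0-f^k(c)|\bigr)\Bigr).
\]
The sum of $\Pi_k/\deg_k(x_k)$ over the times when $B_k$ is special is almost surely finite. Indeed, if $h_\mu>0$, there are finitely many such times by Lemma~\ref{lem:avoid}. Otherwise $\int\log(\deg/\iota)\,d\mu>0$, and the terms decay exponentially. By dominated convergence, the right-hand side is almost surely $o(T)$. So for large $N$, with positive probability,
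\begin{equation}\label{eq:margin}
\sum_{k\ge1}\Pi_k\eta_k<\tfrac13\bigl(T-t(x_0)\bigr).
\end{equation}

We show that \eqref{eq:margin} implies \eqref{eq:dom}. Put $e_k=t(y_k)-t(x_k)$. Using the index $\iota(x_k)$ in (P3), together with \eqref{eq:eta}, we get $e_{k-1}\le\iota(x_k)e_k+\eta_k$. Therefore
\[
\Pi_ke_k\ge e_0-\sum_{j\le k}\Pi_j\eta_j>\tfrac23e_0>2\Pi_k\eta_k,
\]
so $e_k>2\eta_k$. For $j>\iota(x_k)$ it follows that
\[
jt(y_k)-\log|f_j|(y_k)\ge t(x_{k-1})+je_k-\eta_k>t(x_{k-1})+\iota(x_k)e_k+\eta_k\ge t(y_{k-1}).
\]
No such $j$ attains the minimum at $y_k$, which is \eqref{eq:dom}.
\end{proof}

\subsection{Equilibrium states}

Fix $\theta\ge0$. The function $F+\theta\lambda$ is affine and upper semicontinuous on invariant measures. Let $M$ be its maximum, and call the maximizers \emph{equilibrium states}. Almost every ergodic component of an equilibrium state is again one.

\begin{theorem}\label{thm:equilibrium}
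If $M>0$, then the equilibrium state is unique, and hence ergodic.
\end{theorem}

\begin{proof}
Let $y\in\D$ be non-classical. A \emph{lift} of $y$ of length $n$ is a point $y'\in f^{-n}(y)$. Its \emph{initial parts} are the lifts $f^j(y')$, $0\le j\le n$, and its \emph{weight} is
\[
W(y')=e^{-nM}\deg_n(y')\prod_{j<n}w(f^jy')^\theta>0.
\]
Let $Z_n(y)$ be the total weight of the lifts of length $n$.

\begin{claim}\label{cl:growth}
We have $\limsup\frac1n\log Z_n(D)\le0$. There is $C_1$ such that $e^{-C_1t(y)}Z_n(D)\le Z_n(y)\le Z_n(D)$ for all $n$ and $y$.
\end{claim}

\begin{proof}
We follow the usual proof of the variational principle. Let $\nu_n$ give mass $W(B)/Z_n(D)$ to each $B\in\Lev_n$. Put $F_m^\theta(\nu)=F_m(\nu)+\theta\int\log w(x^{(m)})\,d\nu$. This is continuous and concave in $\nu$, and nonincreasing in $m$. For fixed $m$,
\[
nM+\log Z_n(D)=\sum_{j<n}F^\theta_{n-j}(f^j_*\nu_n)\le nF_m^\theta\Bigl(\frac1n\sum_{j<n}f^j_*\nu_n\Bigr)+O(1).
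\]
Pass to a limit measure along a subsequence realizing the upper limit, and then let $m\to\infty$. This gives the first assertion.

The upper bound on $Z_n(y)$ follows from (P1) and the monotonicity of $w$. For the lower bound fix $B\in\Lev_n$, and choose a lift $y'\le B$ with probability $\deg_n(y')/\deg_n(B)$. Put $B_k=f^{n-k}(B)$ and $y_k=f^{n-k}(y')$. By Lemma~\ref{lem:sum}, the expectation of $\log w(B_k)-\log w(y_k)$ is at most $t(y)\sum_cb(c)/\deg_k(B_k)$. It is zero unless $B_k$ lies above a critical point. At each such time $\deg(B_k)\ge2$, so the sum of $1/\deg_k(B_k)$ over these times is at most one. By Jensen's inequality, the lifts of $y$ below $B$ have total weight at least $e^{-C_1t(y)}W(B)$, where $C_1=\theta\sum_cb(c)$.
\end{proof}

Thus $g_s(y)=\sum_{n\ge0}e^{-sn}Z_n(y)$ is finite for $s>0$.

\begin{claim}\label{cl:positive}
Every ergodic equilibrium state has $h_\mu>0$ or $\chi(\mu)>0$.
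\end{claim}

\begin{proof}
Suppose that $h_\mu=0$. If $\mu$ is classical, then $\theta\lambda(\mu)=M>0$, so $\chi(\mu)>0$.

Let $\mu$ be non-classical. Take a pointwise cluster point $v$ of $g_s/g_s(D)$ as $s\downarrow0$, on the countable set of level points. It is monotone, so we may extend it by $v(x)=\lim_nv(x^{(n)})$ for $x\in J$. By Claim~\ref{cl:growth}, $e^{-C_1t}\le v\le1$. The inequality $\sum_{f^n(y')=y}W(y')v(y')\le v(y)$ holds at level points, and passes to the limit at non-classical points of $J$.

Choose $n$ with $a_n\ge2$. Every point then has at least two lifts of length $n$, so $\log W(x)<\log v(f^nx)-\log v(x)$ almost everywhere. The left side has integral zero, because $h_\mu=0$. This contradicts Lemma~\ref{lem:erg}.
\end{proof}

Call a lift $V$ of length $n$ \emph{regular} if none of $V,\dots,f^{n-1}(V)$ lies above a zero of $w$. If $V$ is a regular lift of $U$ and $y\le U$ is non-classical, then the lifts of $y$ below $V$ are regular, and their weights add up to $W(V)$. We say that they \emph{follow} $V$. A family of lifts is \emph{free} if no member is an initial part of another.

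\begin{claim}\label{cl:kraft}
A free family of regular lifts of a level point $U$, all lying below $U$, has total weight at most one.
\end{claim}

\begin{proof}
Let $\gamma_s\ge1$ be the infimum of $g_s(y)$ over non-classical $y\le U$. Let $n(V)$ denote the length of $V$. By freeness, $g_s(y)\ge\gamma_s\sum_Ve^{-sn(V)}W(V)$ for every such $y$. Take the infimum over $y$ and let $s\downarrow0$.
\end{proof}

Suppose that $\mu_0\ne\mu_1$ are ergodic equilibrium states. Choose a locally constant $g$ with $\int g\,d\mu_i=i$. By Claim~\ref{cl:positive} and Lemma~\ref{lem:avoid}, there are $m$ and $U_0,U_1\in\Lev_m$ with the following property. With positive probability for $\mu_i$, we have $x_0^{(m)}=U_i$ and all the lifts $V_n=x_n^{(m+n)}$ are regular. We may assume that $g$ is constant on the elements of $\Lev_m$. The \emph{average} of a lift $V$ of length $n$ is then the mean of $g$ over $V,\dots,f^{n-1}(V)$.

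There is a level point $U_i'$ with $\mu_i(U_i')>0$ which has a regular lift $Q_i$ below $U_{1-i}$. To see this, it suffices to find $z'\in J$ below $U_{1-i}$ whose orbit reaches the support of $\mu_i$ without first passing above a zero of $w$. One then takes $Q_i=z'^{(N)}$ with $N$ large. If $\mu_i$ is non-atomic, choose a point of its support lying above no point of a critical orbit. Otherwise $\mu_i$ is carried by a repelling cycle, and we choose a point from Lemma~\ref{lem:weight}(2) outside the critical orbits. In both cases, let $z'$ be a preimage of this point under $f^m$ below $U_{1-i}$.

\begin{claim}\label{cl:families}
There are $c>0$ and $n_0$ such that, for $i=0,1$ and every $N$, there is a finite free family $\mathcal F_i(N)$ of regular lifts of $U_i$ with total weight at least $c$. Its members lie below $U_i'$ and have length at least $N$. All their initial parts of length at least $n_0$ have average within $1/4$ of $i$.
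\end{claim}

\begin{proof}
Given $x_0\le U_i$, let $\pi(V)$ be the conditional probability that $V_n=V$. By (P1), the numbers $\pi(V_n)\deg_n(x_n)/\deg_n(V_n)$ define a second probability on the backward orbits of $x_0$. Hence the likelihood ratio
\[
\rho_n=\frac{\pi(V_n)\deg_n(x_n)}{\deg_n(V_n)\,q(x_1)\cdots q(x_n)}
\]
is a nonnegative supermartingale, and is almost surely bounded. If $V_n$ is regular, then $W(V_n)=\pi(V_n)e^{S_n}/\rho_n$, where
\[
S_n=\sum_{k=1}^n(-\log q+\log\deg+\theta\log w-M)(x_k).
\]
The summands have mean zero.

By Lemma~\ref{lem:erg}(2) and the ergodic theorem, we can fix $x_0$, $c'>0$ and $n_0$ such that the following hold with conditional probability at least $c'$. All $V_n$ are regular. Their averages are within $1/4$ of $i$ for $n\ge n_0$. For infinitely many $n$,
\[
V_n\le U_i'\quad\text{and}\quad W(V_n)\ge c'\pi(V_n).
\]
Stop each of these orbits at the first such $n\ge N$. The stopping condition depends only on $V_n$, so the resulting lifts form a free family. Its weight is at least $c'^2$. Take a finite subfamily of weight at least $c'^2/2$.
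\end{proof}

Choose inductively $n_0\le N_1\ll N_1'\ll N_2\ll N_2'\ll\cdots$. Let $\mathcal G_j$ consist of the lifts of $U_0$ which follow, in this order, a member of $\mathcal F_0(N_j)$, the lift $Q_0$, a member of $\mathcal F_1(N_j')$, and the lift $Q_1$. This is a finite free family of regular lifts below $U_0$. Its weight is at least $c^2W(Q_0)W(Q_1)$.

If $N_j'$ is large enough, all members of $\mathcal G_j$ have average greater than $1/2$. Take $N_{j+1}$ larger than all their lengths. In any later family, the initial parts of these lengths have average less than $1/4$. Hence $\bigcup_j\mathcal G_j$ is free. Its weight is infinite, which contradicts Claim~\ref{cl:kraft}.
\end{proof}

\section{Main result}

We now combine the two tools. Dominated measures handle limits at finite depth, and equilibrium states handle limits at infinite depth.

\begin{theorem}\label{thm:main}
Let $f\in K[z]$ have degree $d\ge2$.
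\begin{enumerate}
\item If $f$ has a repelling periodic point, or if $f$ is defined over a finite extension of $\mathbb{Q}_p$ contained in $K$, then $(J,f)$ has a measure of maximal entropy.
\item If $f$ has a repelling periodic point, then it has at most one classical and at most one non-classical MME. If moreover $\htop(J,f)=\log d$, the MME is unique. If $\htop(J,f)<\log d$, a classical MME has zero Lyapunov exponent.
\end{enumerate}
\end{theorem}

\begin{proof}
We first construct a limit object which loses no entropy.

\begin{step}
A limit of almost maximal measures.
\end{step}

Let $\hat J$ be the closure of
\[
\bigl\{\bigl(x,t(x),(\deg(f^kx))_{k\ge0}\bigr):x\in J\bigr\}\subset J\times[0,\infty]\times\{1,\dots,d\}^{\mathbb{N}}.
\]
Write its points as $(\xi,\tau,\delta)$. The continuous map $\hat f(\xi,\tau,\delta)=(f(\xi),\Phi(\xi,\tau),(\delta_{k+1})_k)$ preserves $\hat J$. Since $t$ is lower semicontinuous, $\tau\ge t(\xi)$. Also $\delta_0\le\deg(\xi)$. If $\tau<\infty$, then $\delta_0$ attains the minimum in $\Phi(\xi,\tau)$.

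For an $\hat f$-invariant measure $\hat\mu$ with projection $\mu$ to $J$, put
\[
E(\hat\mu)=F(\mu)-\int\log\delta_0\,d\hat\mu.
\]
Take ergodic measures $\mu_n$ on $J$ with $0<h_{\mu_n}\to h$, and lift them to $\hat J$. The lifts satisfy $E=h_{\mu_n}$. By Lemmas~\ref{lem:chi} and~\ref{lem:weight}, they also satisfy $\int(\log w+\Delta)\ge0$. Let $\hat\nu$ be a limit point. The function $\Delta$ is bounded and continuous $\hat\nu$-almost everywhere, while $F$ and $\log w$ are upper semicontinuous. Hence
\begin{equation}\label{eq:limit}
E(\hat\nu)\ge h,\qquad\int(\log w+\Delta)\,d\hat\nu\ge0.
\end{equation}
The sets $\{\tau<\infty\}$ and $\{\tau=\infty\}$ are invariant. Call the normalized restrictions of $\hat\nu$ to them its \emph{finite} and \emph{infinite} parts. One of them may be absent.

\begin{claim}\label{cl:parts}
The finite part satisfies $\delta_0\ge\iota(\xi)$ almost everywhere. The projection of the infinite part satisfies $\lambda\ge0$.
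\end{claim}

\begin{proof}
On $\{\tau<\infty\}$ put $e=\tau-t(\xi)\ge0$. All slopes of $\Phi(\xi,\cdot)$ are at least one, and its right derivative at $t(\xi)$ is $\iota(\xi)$. Hence $e\circ\hat f\ge e$, strictly if $e>0$ and $\iota(\xi)>1$. By Poincar\'e recurrence, almost everywhere $e=0$ or $\iota(\xi)=1$. In both cases $\delta_0\ge\iota(\xi)$.

On the same set $\log|f'|+\Delta=\tau-\tau\circ\hat f$, so the finite part contributes zero to the integral in \eqref{eq:limit}. On the infinite part $\Delta=0$.
\end{proof}

\begin{step}
Existence when $f$ has a repelling periodic point.
\end{step}

Put $M_*=\max\{F(\mu):\lambda(\mu)\ge0\}$. The maximum exists by upper semicontinuity.

\begin{claim}\label{cl:lagrange}
If $M_*\ge h$, then $M_*=h$ and $f$ has an MME. Moreover, there is $\theta\ge0$ such that the maximum of $F+\theta\lambda$ equals $h$.
\end{claim}

\begin{proof}
The set of pairs $(\lambda(\mu),F(\mu))$ is convex, and a repelling cycle gives a pair with $\lambda>0$. By separation, there is $\theta\ge0$ with $F+\theta\lambda\le M_*$ for all invariant measures. A measure $\mu$ realizing $M_*$ is therefore an equilibrium state. It is ergodic by Theorem~\ref{thm:equilibrium}.

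If $\mu$ is classical, then $h_\mu=M_*\ge h$ and we are done. Otherwise Lemma~\ref{lem:chi} gives $\iota=1$ almost everywhere, so $G(\mu)=M_*\ge h$. Now apply Theorem~\ref{thm:dom} and Lemma~\ref{lem:spread}.
\end{proof}

By \eqref{eq:limit}, one of the two parts of $\hat\nu$ has $E\ge h$. If it is the infinite part, then $M_*\ge h$ by Claim~\ref{cl:parts}, and Claim~\ref{cl:lagrange} applies. If it is the finite part, take an ergodic component with $E\ge h$. By Claim~\ref{cl:parts}, its projection has $G\ge h$. Theorem~\ref{thm:dom} and Lemma~\ref{lem:spread} then give an MME.

\begin{step}
Existence over a finite extension of $\mathbb{Q}_p$.
\end{step}

We may assume that there is no repelling periodic point. Then $\lambda=\chi\le0$ for every ergodic measure, by Lemma~\ref{lem:avoid}(2). So almost every ergodic component of the infinite part has $\chi=0$. By Lemma~\ref{lem:chi}, it is classical or has $\iota=1$ almost everywhere.

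We can thus choose an ergodic component $\hat\mu$ of $\hat\nu$ with $E(\hat\mu)\ge h$, whose projection $\mu$ is classical or for which $\delta_0\ge\iota(\xi)$ almost everywhere. If $\delta_0=\deg(\xi)$ almost everywhere, then $h_\mu=E(\hat\mu)$ and $\mu$ is an MME. This includes the classical case. So assume that $\mu$ is non-classical and that $\delta_0<\deg(\xi)$ on a set of positive measure. Note that $G(\mu)\ge E(\hat\mu)\ge h$.

\begin{claim}
If $\mu$ is non-atomic, then it is dominated.
\end{claim}

\begin{proof}
Take a typical backward orbit, and let $m$ be as in Lemma~\ref{lem:avoid}(1). By the definition of $\hat J$ and ergodicity, some $x_k$ is a limit of points of $J$ of smaller degree. Below $x_k^{(m+k)}$ the degree is a nonincreasing function of depth. Hence there is a level point $V\le x_k^{(m+k)}$ with $t(V)>t(x_k)$.

Below each $x_j^{(m+j)}$, the depth of the image is a strictly increasing function of the depth. So $U=f^k(V)$ satisfies $t(U)>t(x_0)$, and every lift $y_j\le x_j^{(m+j)}$ of $U$ satisfies $t(y_j)>t(x_j)$. By (P3), this implies $\deg(y_j)\le\iota(x_j)$. There are countably many pairs $(m,U)$, so one of them occurs with positive probability.
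\end{proof}

In this case Lemma~\ref{lem:spread} gives an MME. In the remaining case, Lemma~\ref{lem:gibbs} applies by the next claim.

\begin{claim}
If $\mu$ is carried by a cycle $\xi_0,\dots,\xi_{r-1}$, then $a_n\ge ce^{nh}$ for some $c>0$ and all $n$.
\end{claim}

\begin{proof}
Since $h_\mu=0$ and $E(\hat\mu)\ge h$, there are integers $\delta_j\ge\iota(\xi_j)$ with
\[
\prod_{j<r}\deg(\xi_j)/\delta_j\ge e^{rh},
\]
and points $x\in J$ arbitrarily close to $\xi_0$ with $\deg(f^jx)=\delta_j$ for $j<r$.

Choose $m$ so large that $\deg(\xi_j^{(m)})=\deg(\xi_j)$, and that every point of $S$ below $\xi_j^{(m)}$ is below $\xi_j$. Let $y\le\xi_j^{(m)}$ be non-classical and incomparable with $\xi_j$. Put
\[
\beta(y)=t(\xi_j)-t(y\vee\xi_j),\qquad \zeta(y)=t(y)-t(y\vee\xi_j).
\]
If $n_l\le d-l$ denotes the number of zeros of $f_l$ below $\xi_j$, then
\begin{equation}\label{eq:cone}
l\,t(y)-\log|f_l|(y)=t(f(\xi_j))+\gamma_l+l\,\zeta(y)-(l+n_l)\beta(y).
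\end{equation}
Here $\gamma_l\ge0$ does not depend on $y$, and $\gamma_{\iota(\xi_j)}=0$. Increase $m$ so that $d\,\beta(y)$ is always smaller than every positive $\gamma_l$.

Suppose that $\deg(y)=\delta_j$. Comparing the indices $\delta_j\ge\iota(\xi_j)$ in \eqref{eq:cone} gives $\gamma_{\delta_j}=0$. Let $y'\le\xi_j^{(m)}$ be another such point, with ratio $\zeta/\beta$ at least that of $y$. We claim that $\deg(y')\le\delta_j$. Let $l>\delta_j$. If $\gamma_l>0$, then $l$ is not a minimizing index at $y'$, because $\beta(y')$ is small. If $\gamma_l=0$, then the difference between the expressions \eqref{eq:cone} for $l$ and $\delta_j$ is homogeneous in $(\zeta,\beta)$, increasing in $\zeta$, and positive at $y$. So it is positive at $y'$, as claimed.

Passing to a preimage below $\xi_{j-1}^{(m)}$ divides $\beta$ by $\deg(\xi_{j-1})$. By (P2), it divides $\zeta$ by at most this number. So the ratio $\zeta/\beta$ does not decrease.

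Take $x\le\xi_0^{(m+r)}$ as above. Then $x\ne\xi_0$, since $h>0$. Let $y=x^{(N)}$, with $N$ so large that $f^j(y)$ is incomparable with $\xi_j$ and has degree $\delta_j$ for $j<r$. Every lift of $y$ along the cycle has ratio at least that of each $f^j(y)$. Hence the lifts below $\xi_j^{(m)}$ have degree at most $\delta_j$. By (P1), $y$ has at least $e^{nrh}$ lifts of length $nr$. Thus $a_{N+nr}\ge e^{nrh}$, and the claim follows because $a_n$ is nondecreasing.
\end{proof}

\begin{step}
The number of MMEs.
\end{step}

Assume again that $f$ has a repelling periodic point. Suppose that $\mu_0\ne\mu_1$ are non-classical MMEs. Both have $G\ge h$, so Theorem~\ref{thm:dom} and Lemma~\ref{lem:spread} apply to them, with a common constant $c$. Choose a locally constant $g$ with $\int g\,d\mu_i=i$, and fix an integer $L$.

For $B\in\Lev_{(L-j)n}$ and $B'\in\Lev_{jn}$, some element of $\Lev_{Ln}$ below $B$ is mapped to $B'$ by $f^{(L-j)n}$. Hence, for $0<j<L$ and large $n$, the average of $g$ is within $1/(3L)$ of $j/L$ along at least $c^2e^{Lnh}$ elements of $\Lev_{Ln}$. These $L-1$ families are disjoint. By \eqref{eq:h} we get $(L-1)c^2\le1$, which is false for large $L$.

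A classical MME has $F=h$ and $\lambda=\chi\ge0$, so $M_*\ge h$. By Claim~\ref{cl:lagrange} it is an equilibrium state, and $\theta\chi=0$. It is unique by Theorem~\ref{thm:equilibrium}. If $\chi>0$, then $\theta=0$ and $Z_n(D)=d^ne^{-nh}$. Claim~\ref{cl:growth} then forces $h=\log d$.

Finally, let $h=\log d$. For every MME $\mu$,
\[
H_\mu(\Lev_n)+\int\log\deg_n(x^{(n)})\,d\mu=\sum_{j=1}^nF_j(\mu)\ge n\log d.
\]
Gibbs' inequality gives $\mu(B)=\deg_n(B)/d^n$ for all $B\in\Lev_n$. This determines $\mu$.
\end{proof}

The measure in the last formula is the canonical measure. We now show that the zero-exponent alternative occurs, and that it produces unexpected values of entropy. Write $H(\sigma)=-\sigma\log\sigma-(1-\sigma)\log(1-\sigma)$.

\begin{theorem}\label{thm:example}
Let $K$ have odd residue characteristic $p$, and let
\[
f(z)=\alpha(z^2-z)^p+\beta z^4+\gamma z,\qquad|\alpha|=e^{pL},\quad|\beta|=e^A,\quad|\gamma|=e^{-C},
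\]
where $0<L<A<C$, $A+C<3L$ and $|p\alpha|<|\gamma|$. Then
\[
\htop(J,f)=\log p+H\Bigl(\frac{A}{A+C}\Bigr)<\log(2p).
\]
The MME is unique, classical, and has zero Lyapunov exponent. It is not the canonical measure.
\end{theorem}

\begin{proof}
The set $f^{-1}(\D)$ lies in the residue classes of $0$ and $1$, and each class carries total degree $p$. On both classes $|f_p|=|\alpha|$ and $|f_j|\le|\alpha|$ for all $j$. For $j\ne p,2p$, the contribution of $\alpha(z^2-z)^p$ to $f_j$ is at most $|p\alpha|$.

On the class of $1$ we have $|f'|=e^A$, and (P3) gives $t(fy)=\min(t(y)-A,\,p(t(y)-L))$. Since $A>L$, this class contains $p$ elements of $\Lev_1$, each of degree one and depth $A$. Each of them contains a repelling fixed point.

The remaining element of $\Lev_1$ is the disc $\{|z|\le e^{-L}\}$, of degree $p$. On it $|f'|=e^{-C}$, because $A-3L<-C$, and $t(fy)=\min(t(y)+C,\,p(t(y)-L))$. Define $t_0$ by $t_0-C=L+t_0/p$. The preimages of a non-classical point of depth $t$ are then as follows:
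\begin{itemize}
\item $p$ points of depth $t+A$;
\item $p$ points of depth $t-C$ if $t>t_0$, or one point of depth $L+t/p$ if $t\le t_0$.
\end{itemize}

Let $\theta=\log(C/A)/(A+C)$ and $u=e^{\theta t}$. Put
\[
h'=\log\bigl(pe^{\theta A}+pe^{-\theta C}\bigr)=\log p+H\bigl(A/(A+C)\bigr).
\]
Since $\theta(L+C)<\log(C/A)<\log2$, we have $e^{\theta L}<pe^{-\theta C}$. Therefore
\begin{equation}\label{eq:super}
\sum_{f(y')=y}u(y')\le e^{h'}u(y),\qquad\text{strictly if }t(y)\le t_0.
\end{equation}
As $u\ge1$, this gives $a_n\le e^{nh'}$.

Conversely, let $jA\ge(N-j)C$. A point of depth $t>t_0+NC$ has at least $p^N\binom Nj$ lifts of length $N$ and depth at least $t$. Starting from a deep level point and iterating, we get $h\ge\log p+\frac1N\log\binom Nj$. Letting $N\to\infty$ with $j/N\to C/(A+C)$ gives $h=h'$.

Suppose that $\mu$ is a non-classical MME. By Lemma~\ref{lem:erg}, $\int\log(e^{-h}u/u\circ f)\,d\mu=-h=\int\log q\,d\mu$. Gibbs' inequality and \eqref{eq:super} force $t>t_0$ almost everywhere, and force $q>0$ at every preimage of almost every point. But repeatedly taking a preimage of depth $t-C$ leads to depth at most $t_0$. This is a contradiction.

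By Theorem~\ref{thm:main}, there is exactly one MME, and it is classical with zero exponent. The canonical measure has exponent $(A-C)/2<0$.
\end{proof}

\begin{remark}
Let $\varpi\in\overline{\mathbb{Q}}_p$ satisfy $\varpi^{7p+13}=p$. Theorem~\ref{thm:example} applies to
\[
f(z)=\varpi^{-7p}(z^2-z)^p+\varpi^{-8}z^4+\varpi^{12}z,
\]
and gives $e^{5\htop}=(5p)^5/108$. Since $p$ is odd, $e^{\htop}$ is not an algebraic integer. If $|K^*|=\mathbb{R}_{>0}$, then $A/(A+C)$ can be any number in $(1/3,1/2)$. The values of $e^{\htop}$ then fill an interval, and so include transcendental numbers.
\end{remark}

\section{Discussion of the results}

For the maps in \cite{OT}, the endpoints have small entropy, so a transient graph leaves no room for an MME. Polynomials behave differently. Backward orbits of discs form a countable graph in which depth plays the role of height. When entropy escapes to infinite depth it is not lost, but reappears on the classical points, as in Theorem~\ref{thm:example}.

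Theorem~\ref{thm:main} falls short of uniqueness in one situation: a classical MME of zero exponent might coexist with a non-classical one. A random walk with zero drift has infinite mean return time, which suggests that this cannot happen. To turn this into a proof one would need to control the passages near critical points, and we have not done so.

\begin{question}
Is the MME of a polynomial with a repelling periodic point always unique?
\end{question}

The two hypotheses in Theorem~\ref{thm:main}(1) serve mainly to produce dominated measures. A repelling point supplies arbitrarily deep discs, while a local field limits the recurrence of special points. Without either, the argument breaks down at aperiodic measures of zero entropy whose backward orbits are special infinitely often.

\begin{question}
Does every polynomial over $\mathbb{C}_p$ have an MME?
\end{question}

Finally, our proofs use the nested levels of a polynomial and the bound $\Delta\le T_0$. The first is not available for connected Julia sets, and the second fails in positive characteristic.

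\begin{question}
Does every rational map over a complete non-archimedean field have an MME?
\end{question}

\end{document}
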